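\documentclass[11pt,a4paper]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}

\DeclareMathOperator{\R}{R}
\DeclareMathOperator{\Ro}{\overline{R}}

\title{Ramsey numbers of linear hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A hypergraph is \emph{linear} if no two of its edges share two vertices.
For a $k$-uniform hypergraph $H$, the \emph{Ramsey number} $\R(H,K^k_n)$ is the least $N$ such that every $k$-uniform hypergraph on $N$ vertices contains a copy of $H$ or an independent set of size~$n$.

We show that for every $\varepsilon>0$ there is a linear $3$-uniform hypergraph $H$ with $\R(H,K^3_n)\ge 2^{n^{1-\varepsilon}}$ for all large $n$.
The previous lower bounds for linear hypergraphs were quasipolynomial.
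Our bound holds for every $3$-uniform hypergraph with no large $3$-partite hole, and thus for some hypergraphs of arbitrarily large girth and for almost all Steiner triple systems.

For every $k\ge 3$, we obtain $k$-uniform hypergraphs of arbitrarily large girth whose Ramsey numbers grow as a tower of height $k-1$.
This height is best possible.
In the ordered setting, the bound $2^{n^{1-\varepsilon}}$ already holds for a hypergraph whose components have two edges each.
\end{abstract}

\section{Introduction}

By Ramsey's theorem~\cite{ramsey}, a large hypergraph that avoids a fixed hypergraph $H$ has a large independent set.
For graphs, the size of this set is polynomial in the number of vertices.
For hypergraphs it can be far smaller, and a basic question is which properties of $H$ are responsible for this.

Our aim is to decide whether it helps to assume that $H$ is locally sparse.
We show that, in the worst case, it helps very little.
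We first fix the notation and recall the known bounds.
Then we state the results and explain where the construction comes from.
Logarithms are binary throughout, and $[n]$ stands for $\{1,\dots,n\}$.

\paragraph{Hypergraphs.}
A \emph{$k$-graph} is a $k$-uniform hypergraph, and $K^k_n$ is the complete $k$-graph on $n$ vertices.
A set of vertices is \emph{independent} if it contains no edge.
For a $k$-graph $H$, let $\R(H,K^k_n)$ be the least $N$ such that every $k$-graph on $N$ vertices contains a copy of $H$ or an independent set of size $n$.
We always regard $H$ as fixed and $n$ as large.

Define towers by $t_1(x)=x$ and $t_{h+1}(x)=2^{t_h(x)}$.
Erd\H{o}s and Rado~\cite{er} proved that for every $k$-graph $H$ there is a constant $C$ such that, for all large $n$,
\begin{equation}
\label{eq_upper}
\R(H,K^k_n)\le t_{k-1}(n^C).
\end{equation}
Conlon, Fox, and Sudakov~\cite{cfs} showed that $\R(K^3_4,K^3_n)\ge 2^{\Omega(n\log n)}$.
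To our knowledge, no fixed $3$-graph is known to require an exponent of larger order.

\paragraph{Sparse hypergraphs.}
A \emph{cycle of length $j\ge2$} consists of distinct edges $e_1,\dots,e_j$ and distinct vertices $v_1,\dots,v_j$ with $v_i\in e_i\cap e_{i+1}$, where the indices are taken modulo $j$.
The \emph{girth} is the length of a shortest cycle, and it is infinite if there is no cycle.
A hypergraph is \emph{linear} if its girth is larger than $2$.

It was a folklore conjecture that $\R(H,K^3_n)$ is polynomial in $n$ for every linear $3$-graph $H$.
This is true if the complete $3$-graph is replaced by a complete $3$-partite one~\cite{fh}.
Conlon, Fox, Gunby, He, Mubayi, Suk, and Verstra\"ete~\cite{cfghmsv} disproved the conjecture by finding, for every $C$, a linear $3$-graph $H$ with
\begin{equation}
\label{eq_quasi}
\R(H,K^3_n)\ge 2^{(\log n)^C}.
\end{equation}
He, Nie, Wigderson, and Yu~\cite{hnwy} extended this to linear $k$-graphs with $k\ge 4$, with the bound $t_{k-2}\bigl(2^{(\log n)^C}\bigr)$.
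These are the best earlier bounds that we know of.
They leave open whether a linear $3$-graph can satisfy $\R(H,K^3_n)\ge 2^{n^c}$ for some $c>0$ and, more generally, whether linear $k$-graphs attain the tower height in~\eqref{eq_upper}.

\paragraph{Ordered hypergraphs.}
An \emph{ordered $3$-graph} is a $3$-graph with a total ordering of its vertices.
The \emph{ordered Ramsey number} $\Ro(\mathcal{M},\mathcal{K}^3_n)$ is the least $N$ such that every ordered $3$-graph on $N$ vertices contains an order-preserving copy of the ordered $3$-graph $\mathcal{M}$ or an independent set of size $n$.
An \emph{interval} of an ordered set is a set of consecutive elements.

\subsection{Our results}

We answer both questions above in the affirmative.
Moreover, we may forbid all short cycles, and not only those of length~$2$.

\begin{theorem}
\label{thm_main}
For all integers $k\ge3$ and $g\ge2$ and every $\varepsilon>0$, there is a $k$-graph $H$ of girth larger than $g$ such that, for all sufficiently large $n$,
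\[
\R(H,K^k_n)\ge t_{k-1}\bigl(n^{1-\varepsilon}\bigr).
\]
\end{theorem}

By~\eqref{eq_upper}, the height of the tower is optimal for every $k$.
For $k=3$, the exponent $n^{1-\varepsilon}$ comes close to the exponent $n\log n$ known for complete $3$-graphs.

The case $k=3$ follows from a general criterion, which we prove in Section~\ref{sec_three}.
A \emph{hole of size $a$} in a $3$-graph is a triple of pairwise disjoint sets of $a$ vertices each such that no edge meets all three sets.

\begin{theorem}
\label{thm_holes}
For every $\varepsilon>0$ there are $\gamma>0$ and $n_0$ with the following property.
If $H$ is a $3$-graph with $v\ge 1/\gamma$ vertices and with no hole of size at least $\gamma v$, then for every $n\ge n_0$ we have
\[
\R(H,K^3_n)\ge 2^{n^{1-\varepsilon}}.
\]
\end{theorem}

A \emph{Steiner triple system} is a $3$-graph in which every pair of vertices lies in exactly one edge.
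DeBiasio and Tait~\cite{dt} proved that, for every $\gamma>0$, the proportion of Steiner triple systems on $v$ vertices that have a hole of size at least $\gamma v$ tends to $0$ as $v$ grows.
Hence nearly exponential growth is typical for these linear $3$-graphs.

\begin{corollary}
For every $\varepsilon>0$, almost every Steiner triple system $H$ satisfies $\R(H,K^3_n)\ge 2^{n^{1-\varepsilon}}$ for all sufficiently large $n$.
\end{corollary}

If the vertices are ordered, then no cycles are needed at all.

\begin{theorem}
\label{thm_ordered}
For every $\varepsilon>0$ there is an ordered $3$-graph $\mathcal{M}$, each of whose components consists of two edges with one common vertex, such that, for all sufficiently large $n$,
\[
\Ro(\mathcal{M},\mathcal{K}^3_n)\ge 2^{n^{1-\varepsilon}}.
\]
\end{theorem}

In Section~\ref{sec_girth} we construct hypergraphs of large girth with no large holes, and we pass to higher uniformities.
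This completes the proof of Theorem~\ref{thm_main}.

\subsection{Motivation}

This subsection describes the ideas that we borrow and the one that we add.
The proofs do not depend on it.

\paragraph{Ordered matchings.}
Balko, Cibulka, Kr\'al, and Kyn\v{c}l~\cite{bckk} and, independently, Conlon, Fox, Lee, and Sudakov~\cite{cfls} found ordered matchings with superpolynomial ordered Ramsey numbers.
Their coloring is a lexicographic power, so its vertex set is cut into nested intervals.
Their matching has an edge between any two long intervals.
Hence, wherever it is placed, it behaves like a complete graph on some of the intervals of the coloring.

We use the same mechanism.
In a linear $3$-graph $H$, the pairs that form an edge with a given vertex $x$ are a matching, the \emph{link} of $x$.
Our host $3$-graph has vertex set $\{0,1\}^m$, which is cut into nested intervals by the prefixes.
If $H$ has no large hole, then in every placement of $H$ some link contains two pairs that overlap in a prescribed way with respect to these intervals.
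We build the host so that no link has two such pairs.
The $3$-graph in Theorem~\ref{thm_ordered} is obtained like the basic matching in~\cite{bckk}, by expanding the vertices of a complete structure into intervals.

\paragraph{Stepping up.}
Hypergraphs on $\{0,1\}^m$ defined by prefixes go back to the stepping-up construction of Erd\H{o}s, Hajnal, and Rado~\cite{ehr}.
The bound~\eqref{eq_quasi} was proved in~\cite{cfghmsv} by combining such a construction with a random linear $3$-graph.
There, an auxiliary graph on the $m$ coordinates decides whether a triple is an edge, according to the two coordinates at which the triple branches.
An independent set of $h$ coordinates then yields an independent set of $2^h$ vertices, and this limits the method.

\paragraph{Random marks.}
We drop the auxiliary graph and let every vertex mark its own random set of prefixes.
Attaching independent random labels to each vertex is familiar from the constructions in~\cite{cfs,fh}.
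The new point is the rule by which the marks are read.
A pair belongs to the link of $x$ if $x$ has marks shortly \emph{after} the pair branches, and no marks at a few later checkpoints.
Two overlapping pairs then make contradictory demands on one mark.
On the other hand, every set of $n$ vertices contains $\lfloor n/2\rfloor$ pairs that read disjoint sets of marks, so independent sets are small.


\section{Lower bounds for $3$-uniform hypergraphs}
\label{sec_three}

This section contains the main construction and the proofs of Theorems~\ref{thm_holes} and~\ref{thm_ordered}.

\subsection{Binary trees}

The \emph{nodes} of the binary tree $T_m$ are the binary strings of length at most $m$.
The strings of length $m$ are the \emph{leaves}, and the other nodes are \emph{inner}.
We order the leaves lexicographically.
The length $|w|$ of a node $w$ is its \emph{depth}.
We write $w|_d$ for the prefix of $w$ of length $d$, and $y\wedge z$ for the longest common prefix of $y$ and $z$.

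For a set $S$ of leaves and a node $w$, let $S(w)$ be the set of those elements of $S$ that have $w$ as a prefix.
This set is an interval of $S$.
For distinct leaves $y$ and $z$, the \emph{path} $P(y,z)$ is the set of all prefixes of $y$ and of $z$ with length at least $|y\wedge z|$.

Three distinct leaves can be named $x,y,z$ so that $|x\wedge y|=|x\wedge z|<|y\wedge z|$.
The leaf $x$ is then determined uniquely, and we call it the \emph{outer} leaf of the triple.
Note that a leaf $x$ is the outer leaf of $\{x,y,z\}$ whenever $y\wedge z$ is not a prefix of $x$.

\begin{lemma}
\label{lem_paths}
Every set $S$ of an even number of leaves can be partitioned into pairs whose paths are pairwise disjoint.
\end{lemma}

\begin{proof}
We use induction on $|S|$, the empty set being trivial.
Choose distinct $y,z\in S$ such that $w=y\wedge z$ is as deep as possible.
Then $S(w)=\{y,z\}$, since among three leaves in $S(w)$ two would have a longer common prefix.
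Every node of $P(y,z)$ has $w$ as a prefix, while no node on a path between two leaves of $S\setminus\{y,z\}$ does.
So we may add the pair $\{y,z\}$ to a partition of $S\setminus\{y,z\}$ given by the induction hypothesis.
\end{proof}

\begin{lemma}
\label{lem_spine}
Let $f$ be a positive integer and let $S$ be a set of at least $2\cdot3^f$ leaves.
Then there are inner nodes $w_0,w_1,\dots,w_f$, each a proper prefix of the next, such that for every $i\in[f]$,
\[
|S(w_i)|\ge |S|/3^f \qquad\text{and}\qquad |S(w_{i-1})\setminus S(w_i)|\ge |S|/3^f .
\]
\end{lemma}

\begin{proof}
Walk from the root to a leaf, always moving from a node $w$ to a child $w'$ with $|S(w')|\ge|S(w)|/2$.
Let $w_0$ be the root.
Suppose that $i\le f$ and that we have found $w_{i-1}$ on the walk with $|S(w_{i-1})|\ge|S|/3^{i-1}$.
Let $w_i$ be the first later node of the walk with $|S(w_i)|\le\frac23|S(w_{i-1})|$.
It exists, as $|S(w_{i-1})|\ge2$ and the walk ends at a leaf.
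The parent of $w_i$ violates this inequality, so $|S(w_i)|>\frac13|S(w_{i-1})|$.
Thus both $S(w_i)$ and $S(w_{i-1})\setminus S(w_i)$ have at least $|S|/3^i$ elements.
In particular $|S(w_i)|\ge2$, so $w_i$ is inner.
\end{proof}

\subsection{The construction}

Theorems~\ref{thm_holes} and~\ref{thm_ordered} are both consequences of the following statement.
Its essential feature is that $f$ does not depend on $K$.

\begin{theorem}
\label{thm_host}
Let $s\ge1$ and $K\ge2$ be integers, and let $m=K^s$ and $f=6^s$.
There is a $3$-graph $G$ on the $2^m$ leaves of $T_m$ with the following properties.
\begin{enumerate}
\item[{\rm 1)}] There is no independent set of size $14K^2m$ in $G$.
\item[{\rm 2)}] Every set $S$ of at least $2\cdot3^f$ leaves has pairwise disjoint subsets $X,Y,Y',Z$, each of size at least $|S|/3^f$ and each a union of at most two intervals of $S$, such that $G$ has no two edges $\{x,y,z\}$ and $\{x,y',z'\}$ with $x\in X$, $y\in Y$, $y'\in Y'$, and $z,z'\in Z$.
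\end{enumerate}
\end{theorem}

\paragraph{Checkpoints.}
We divide the set $\{0,1,\dots,m-1\}$ of depths of inner nodes into nested intervals.
For $0\le a\le s$, a \emph{block of order $a$} is a set $\{bK^a,\dots,(b+1)K^a-1\}$ with $0\le b<K^{s-a}$.
A block of order $a\ge1$ is a disjoint union of $K$ blocks of order $a-1$, which we call its \emph{parts}.

Let $0\le i<j<m$.
Let $B$ be the smallest block that contains $i$ and $j$; equivalently, $i$ and $j$ lie in different parts of $B$.
Let $L$ be the size of the parts of $B$.
The set of \emph{checkpoints} of the pair $(i,j)$ is
\[
C(i,j)=\{d : d \text{ is a multiple of } L \text{ and } j<d\le 1+\max B\}.
\]
It contains $1+\max B$, it has at most $K$ elements, and all its elements are at most $m$.
We denote its smallest element by $c(i,j)$.

\paragraph{Edges.}
For every leaf $x$ and every node $w$ of $T_m$, we let $x$ \emph{mark} $w$ with probability $1/K$, all these choices being independent.
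Consider a triple $\{x,y,z\}$ with outer leaf $x$, and put $i=|x\wedge y|$ and $j=|y\wedge z|$.
The triple is an edge of $G$ if and only if
\begin{enumerate}
\item[(a)] $x$ marks both $y|_d$ and $z|_d$ for $d=c(i,j)$, and
\item[(b)] $x$ marks neither $y|_d$ nor $z|_d$ for every other $d\in C(i,j)$.
\end{enumerate}
Since all checkpoints are larger than $j$, the $2|C(i,j)|$ nodes in (a) and (b) are distinct and lie in $P(y,z)$.
Hence the triple is an edge with probability
\begin{equation}
\label{eq_prob}
\frac1{K^2}\left(1-\frac1K\right)^{2(|C(i,j)|-1)}\ge\frac1{K^2}\left(1-\frac1K\right)^{2(K-1)}\ge\frac{1}{e^2K^2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm_host}]
We show that property~1) holds with positive probability and that property~2) holds for every choice of the marks.

\smallskip
\emph{Property 1).}
Let $n=14K^2m$ and fix a set $S$ of $n$ leaves.
By Lemma~\ref{lem_paths}, we can split $S$ into $n/2$ pairs with pairwise disjoint paths.
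In particular, the inner nodes $y\wedge z$ are distinct for distinct pairs $\{y,z\}$.
A leaf $x\in S$ has only $m$ inner prefixes.
So for at least $n/2-m\ge6K^2m$ of our pairs $\{y,z\}$, the node $y\wedge z$ is not a prefix of $x$, and thus $\{x,y,z\}$ is a triple with outer leaf $x$.

Altogether we obtain at least $6K^2mn$ triples in $S$.
Whether such a triple is an edge depends only on the marks made by $x$ in $P(y,z)$.
Two of the triples either have different outer leaves or use disjoint paths, so all these events are mutually independent.
By~\eqref{eq_prob}, the set $S$ is independent with probability at most $\exp(-6mn/e^2)$.
There are at most $2^{mn}$ choices of $S$, and $6/e^2>\ln2$.
Therefore, with positive probability, $G$ has no independent set of size~$n$.

\smallskip
\emph{Property 2).}
Let $w_0,\dots,w_f$ be the nodes given by Lemma~\ref{lem_spine} for $S$, and let $D$ be the set of their depths.
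If $D$ met at most six parts of every block of positive order, then, by induction on $a$, every block of order $a$ would contain at most $6^a$ elements of $D$.
This is impossible for $a=s$, since $|D|=6^s+1$.
Hence there is a block $B$ and there are seven nodes $u_1,\dots,u_7$ among $w_0,\dots,w_f$ whose depths $d_1<\dots<d_7$ lie in seven different parts of $B$.
We set
\[
X=S(u_1)\setminus S(u_2),\quad Y=S(u_3)\setminus S(u_4),\quad Y'=S(u_5)\setminus S(u_6),\quad Z=S(u_7).
\]
The sets $S(u_1)\supseteq\dots\supseteq S(u_7)$ are nested intervals of $S$.
So $X,Y,Y',Z$ are pairwise disjoint and each of them is a union of at most two intervals.
By Lemma~\ref{lem_spine}, each has at least $|S|/3^f$ elements.

Suppose for contradiction that $\{x,y,z\}$ and $\{x,y',z'\}$ are edges of $G$, where $x\in X$, $y\in Y$, $y'\in Y'$, and $z,z'\in Z$.
The node $u_2$ is a prefix of $y,y',z,z'$ but not of $x$.
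Thus $x$ is the outer leaf of both triples, and $|x\wedge y|=|x\wedge y'|$.
Denote this number by $i$, and let $j=|y\wedge z|$ and $j'=|y'\wedge z'|$.
The definition of the four sets gives
\[
d_1\le i<d_2<d_3\le j<d_4<d_5\le j'<d_6<d_7 .
\]
Consequently, $i,j,j',d_7$ lie in four different parts of $B$.
In particular, $B$ is the smallest block containing $i$ and $j$, and also the smallest block containing $i$ and $j'$.

Let $L$ be the size of the parts of $B$.
Then $c=c(i,j)$ and $c'=c(i,j')$ are the least multiples of $L$ exceeding $j$ and $j'$, respectively.
As $j$, $j'$, and $d_7$ lie in different parts, we have
\[
j<c\le j'<c'\le d_7\le\max B .
\]
It follows that $c'\in C(i,j)\setminus\{c\}$.
Moreover, $z|_{c'}=z'|_{c'}$, since $u_7$ is a prefix of both $z$ and $z'$.
By condition~(a) for the edge $\{x,y',z'\}$, the leaf $x$ marks this node.
By condition~(b) for the edge $\{x,y,z\}$, it does not.
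This contradiction finishes the proof.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm_holes} and~\ref{thm_ordered}}

The parameters are the same in both proofs.
Given $\varepsilon>0$, fix $s$ with $s/(s+2)>1-\varepsilon$ and let $f=6^s$.
For $n$ sufficiently large in terms of $\varepsilon$, the integer $K=\lfloor(n/14)^{1/(s+2)}\rfloor$ satisfies $K\ge2$ and $K^s\ge n^{1-\varepsilon}$.
Let $G$ be the $3$-graph from Theorem~\ref{thm_host} for $s$ and $K$.
It has at least $2^{n^{1-\varepsilon}}$ vertices, and it has no independent set of size $n$, because $14K^{s+2}\le n$.
It remains to show that $G$ avoids the required $3$-graphs.

\begin{proof}[Proof of Theorem~\ref{thm_holes}]
Let $\gamma=1/(2\cdot3^f)$ and let $H$ be as in the statement.
Suppose that $G$ contains a copy of $H$, and identify $H$ with this copy.
Its vertex set $S$ has size $v\ge2\cdot3^f$, so property~2) gives sets $X,Y,Y',Z\subseteq S$, each of size at least $2\gamma v$.

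Let $X_1$ be the set of vertices of $X$ that lie in no edge of $H$ meeting both $Y$ and $Z$.
No edge of $H$ meets all of $X_1,Y,Z$, so $|X_1|<\gamma v$.
Likewise, fewer than $\gamma v$ vertices of $X$ lie in no edge of $H$ meeting both $Y'$ and $Z$.
Hence some vertex of $X$ lies in an edge of each kind, contrary to property~2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_ordered}]
Let $q=4\cdot3^f$.
The vertex set of $\mathcal{M}$ consists of consecutive intervals $J_1,\dots,J_q$.
For every ordered quadruple $(a,b,c,d)$ of distinct elements of $[q]$, we create five new vertices $x\in J_a$, $y\in J_b$, $y'\in J_c$, and $z,z'\in J_d$, together with the edges $\{x,y,z\}$ and $\{x,y',z'\}$.
The order inside each interval is arbitrary.
By symmetry, all the intervals $J_a$ have the same size $v/q$, where $v=5q(q-1)(q-2)(q-3)$ is the number of vertices of $\mathcal{M}$.

Suppose that $G$, ordered lexicographically, contains an order-preserving copy of $\mathcal{M}$ with vertex set $S$.
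Take the sets $X,Y,Y',Z$ from property~2).
Each of them contains an interval of $S$ with at least $v/(2\cdot3^f)=2v/q$ elements, and therefore contains one of $J_1,\dots,J_q$.
Say that $J_a\subseteq X$, $J_b\subseteq Y$, $J_c\subseteq Y'$, and $J_d\subseteq Z$.
The four indices are distinct, and the two edges created for $(a,b,c,d)$ contradict property~2).
\end{proof}


\section{Hypergraphs of large girth}
\label{sec_girth}

In this section we prove Theorem~\ref{thm_main}.
The arguments here are adaptations of known ones, and we give them in full.

\subsection{Sparse hypergraphs that meet all large sets}

The next lemma plays the role of the matching with an edge between any two long intervals.
The proof follows the probabilistic construction of hypergraphs of large girth by Erd\H{o}s and Hajnal~\cite{eh}, with a copy of $F$ placed on each edge as in the work of Ne\v{s}et\v{r}il and R\"odl~\cite{nr}.

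\begin{lemma}
\label{lem_plant}
Let $k,g\ge2$, let $\gamma>0$, and let $F$ be a $k$-graph on $[f]$ of girth larger than $g$.
For every sufficiently large $v$, there is a $k$-graph $H$ on $[v]$ of girth larger than $g$ with the following property.
For all pairwise disjoint sets $Z_1,\dots,Z_f\subseteq[v]$ of size at least $\gamma v$, there is a copy of $F$ in $H$ whose $i$th vertex lies in $Z_i$ for every $i\in[f]$.
\end{lemma}

\begin{proof}
Fix an integer $C\ge8f/\gamma^f$.
Choose $Cv$ injections $\varphi_a\colon[f]\to[v]$ independently and uniformly at random.
An injection $\varphi_a$ \emph{fits} a tuple $(Z_1,\dots,Z_f)$ as in the statement if $\varphi_a(i)\in Z_i$ for all~$i$.
This has probability at least $\gamma^f$, so the expected number of fitting injections is at least $8fv$.
By the Chernoff bound, fewer than $4fv$ injections fit with probability at most $e^{-fv}$.
There are at most $(f+1)^v$ tuples and $f+1<e^f$.
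Thus, with probability tending to $1$, at least $4fv$ injections fit every tuple.

Let $I$ be the bipartite graph that joins each index $a$ to the vertices in the image of $\varphi_a$.
The image of $\varphi_a$ contains two given vertices with probability at most $(f/v)^2$.
So the expected number of cycles of length $2j$ in $I$ is at most $(Cv)^jv^j(f/v)^{2j}=(Cf^2)^j$.
By Markov's inequality, with probability tending to $1$, the graph $I$ has fewer than $v$ cycles of length at most $2g$.

Fix an outcome with both properties, and delete one index from each of these cycles.
Every tuple still has a fitting injection.
Let $H$ be the union of the copies $\varphi_a(F)$ over the remaining indices.
Two of these copies share at most one vertex, so every edge of $H$ belongs to exactly one of them.

Suppose that $H$ has a cycle with edges $e_1,\dots,e_j$ and vertices $v_i\in e_i\cap e_{i+1}$, where $j\le g$.
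Its edges do not all belong to one copy, by the assumption on $F$.
For every $i$ such that $e_i$ and $e_{i+1}$ belong to different copies, take the two edges of $I$ that join $v_i$ to the indices of these copies.
The chosen edges are distinct and form a closed walk of length at most $2j$.
Hence $I$ has a cycle of length at most $2g$ that uses only remaining indices, a contradiction.
\end{proof}

\subsection{Higher uniformities}

For linear hypergraphs, a stepping-up lemma of the following kind is due to He, Nie, Wigderson, and Yu~\cite{hnwy}.
We need a version that preserves the girth.

\begin{lemma}
\label{lem_step}
Let $k\ge4$ and $g\ge2$, and let $H$ be a $(k-1)$-graph of girth larger than $g$ with at least one edge.
There is a $k$-graph $H'$ of girth larger than $g$ such that, for every $n\ge k$,
\[
\R(H',K^k_{n+1})-1\ge2^{\R(H,K^{k-1}_n)-1}.
\]
\end{lemma}

\begin{proof}
Let $H$ have vertex set $[h]$.
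Extend each edge of $H$ by its own new vertex, and number the new vertices $h+1,\dots,f$.
This gives a $k$-graph $F$ on $[f]$ with the same girth as $H$.
Let $H'$ be given by Lemma~\ref{lem_plant} for $F$, $\gamma=3^{-f}$, and some $v\ge2\cdot3^f$.

Let $m=\R(H,K^{k-1}_n)-1$, and let $G$ be a $(k-1)$-graph on $\{0,\dots,m-1\}$ with no copy of $H$ and no independent set of size $n$.
The \emph{branching nodes} of a nonempty set $S$ of leaves of $T_m$ are the nodes $y\wedge z$ for distinct $y,z\in S$.
There are exactly $|S|-1$ of them.
We call $S$ a \emph{comb} if, of any two of its branching nodes, one is a prefix of the other.
We define a $k$-graph $G'$ on the leaves of $T_m$ as follows.
Every $k$-set that is not a comb is an edge.
A comb of size $k$ is an edge if and only if the depths of its $k-1$ branching nodes form an edge of $G$.

First we show that every set $S$ of $n+1$ leaves contains an edge of $G'$.
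If $S$ is not a comb, then some four of its leaves do not form a comb.
As $k\ge4$, they extend to a $k$-subset of $S$, and this subset is an edge.
If $S$ is a comb, then its $n$ branching nodes have distinct depths, and so the depths of some $k-1$ of them form an edge of $G$.
Let these nodes be $b_1,\dots,b_{k-1}$, in the order of increasing depth.
For each $i\le k-2$, choose a leaf of $S$ below the child of $b_i$ that is not a prefix of $b_{k-1}$.
Choose also one leaf of $S$ below each child of $b_{k-1}$.
The $k$ chosen leaves have branching nodes $b_1,\dots,b_{k-1}$, so they form an edge.

Now suppose that $G'$ contains a copy of $H'$ with vertex set $S$.
Take the nodes $w_0,\dots,w_f$ from Lemma~\ref{lem_spine} and let $Z_i=S(w_{i-1})\setminus S(w_i)$ for $i\in[f]$.
By the choice of $H'$, there is a copy of $F$ in $G'$ with vertices $x_i\in Z_i$.
Let $b_i=x_i\wedge w_f$.
Then $|w_{i-1}|\le|b_i|<|w_i|$, and $x_i\wedge x_j=b_i$ whenever $i<j$.
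Consequently, for an edge $\{i_1<\dots<i_k\}$ of $F$, the set $\{x_{i_1},\dots,x_{i_k}\}$ is a comb with branching nodes $b_{i_1},\dots,b_{i_{k-1}}$.
Since this comb is an edge of $G'$, the depths of these nodes form an edge of $G$.
The sets $\{i_1,\dots,i_{k-1}\}$ obtained in this way are exactly the edges of $H$.
So the injective map $i\mapsto|b_i|$, for $i\in[h]$, embeds $H$ in $G$, a contradiction.

Thus $G'$ has $2^m$ vertices, no copy of $H'$, and no independent set of size $n+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
We may assume that $\varepsilon<1$.
Let $\gamma$ be given by Theorem~\ref{thm_holes} for $\varepsilon/2$.
Apply Lemma~\ref{lem_plant} with this $\gamma$, with $F$ a single triple, and with a large $v\ge1/\gamma$.
We obtain a $3$-graph $H_3$ of girth larger than $g$ with no hole of size at least $\gamma v$.
By Theorem~\ref{thm_holes}, for all sufficiently large $n$,
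\[
\R(H_3,K^3_{n-k+3})-1\ge2^{(n-k+3)^{1-\varepsilon/2}}-1\ge2^{n^{1-\varepsilon}}.
\]
Applying Lemma~\ref{lem_step} $k-3$ times, we obtain a $k$-graph $H_k$ of girth larger than $g$ with
\[
\R(H_k,K^k_n)-1\ge t_{k-2}\bigl(\R(H_3,K^3_{n-k+3})-1\bigr)\ge t_{k-1}\bigl(n^{1-\varepsilon}\bigr). \qedhere
\]
\end{proof}


\section{Open problems}

Theorem~\ref{thm_main} and the bound~\eqref{eq_upper} determine the largest tower height for linear hypergraphs, but not the power of $n$ at the top of the tower.
The constant $C$ in~\eqref{eq_upper} depends on $H$, and we have not improved this upper bound for linear $H$.

\begin{problem}
Does every linear $3$-graph $H$ satisfy $\R(H,K^3_n)\le2^{O(n)}$?
\end{problem}

The constant $\gamma$ in Theorem~\ref{thm_holes} is very small, so our examples have many vertices.
In particular, the theorem says nothing about the Fano plane.

\begin{problem}
If $H$ is the Fano plane, is there a constant $c>0$ such that $\R(H,K^3_n)\ge2^{n^c}$ for all large $n$?
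\end{problem}

The contradiction in the proof of Theorem~\ref{thm_host} comes from two edges with a common outer leaf.
Hence the argument does not apply to $3$-graphs with pairwise disjoint edges, which are the direct analogue of the matchings in~\cite{bckk,cfls}.

\begin{problem}
How fast can $\Ro(\mathcal{M},\mathcal{K}^3_n)$ grow for a fixed ordered $3$-graph $\mathcal{M}$ with pairwise disjoint edges?
In particular, is it always at most quasipolynomial in $n$?
\end{problem}

\begin{thebibliography}{99}

\bibitem{bckk}
M.~Balko, J.~Cibulka, K.~Kr\'al, and J.~Kyn\v{c}l,
Ramsey numbers of ordered graphs,
\emph{Electron. J. Combin.} 27 (2020), P1.16; arXiv:1310.7208.

\bibitem{cfghmsv}
D.~Conlon, J.~Fox, B.~Gunby, X.~He, D.~Mubayi, A.~Suk, and J.~Verstra\"ete,
On off-diagonal hypergraph Ramsey numbers,
\emph{Int. Math. Res. Not.} (2025); arXiv:2404.02021.

\bibitem{cfls}
D.~Conlon, J.~Fox, C.~Lee, and B.~Sudakov,
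Ordered Ramsey numbers,
\emph{J. Combin. Theory Ser. B} 122 (2017), 353--383.

\bibitem{cfs}
D.~Conlon, J.~Fox, and B.~Sudakov,
Hypergraph Ramsey numbers,
\emph{J. Amer. Math. Soc.} 23 (2010), 247--266.

\bibitem{dt}
L.~DeBiasio and M.~Tait,
Large monochromatic components in $3$-edge-colored Steiner triple systems,
\emph{J. Combin. Des.} 28 (2020), 428--444.

\bibitem{eh}
P.~Erd\H{o}s and A.~Hajnal,
On chromatic number of graphs and set-systems,
\emph{Acta Math. Acad. Sci. Hungar.} 17 (1966), 61--99.

\bibitem{ehr}
P.~Erd\H{o}s, A.~Hajnal, and R.~Rado,
Partition relations for cardinal numbers,
\emph{Acta Math. Acad. Sci. Hungar.} 16 (1965), 93--196.

\bibitem{er}
P.~Erd\H{o}s and R.~Rado,
Combinatorial theorems on classifications of subsets of a given set,
\emph{Proc. London Math. Soc.} (3) 2 (1952), 417--439.

\bibitem{fh}
J.~Fox and X.~He,
Independent sets in hypergraphs with a forbidden link,
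\emph{Proc. London Math. Soc.} 123 (2021), 384--409.

\bibitem{hnwy}
X.~He, J.~Nie, Y.~Wigderson, and H.-H.~H.~Yu,
Off-diagonal Ramsey numbers for linear hypergraphs,
arXiv:2507.05641 (2025).

\bibitem{nr}
J.~Ne\v{s}et\v{r}il and V.~R\"odl,
On a probabilistic graph-theoretical method,
\emph{Proc. Amer. Math. Soc.} 72 (1978), 417--421.

\bibitem{ramsey}
F.~P.~Ramsey,
On a problem of formal logic,
\emph{Proc. London Math. Soc.} (2) 30 (1930), 264--286.

\end{thebibliography}

\end{document}
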